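\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newcommand{\eps}{\epsilon}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\TM}{\mathsf{M}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\title{The $\eps$-Capacity of the Arbitrarily-Varying Channel Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest rate achievable at a fixed average error probability $\eps$ is studied for the discrete memoryless arbitrarily-varying channel (AVC) with a cost constraint and no shared randomness. For $\eps<1/3$ this rate equals the single-letter capacity. It is shown that for $\eps=0.49905$, and for every $\eps<1/2$ close enough to $1/2$, no algorithm can approximate it to within any additive constant. This holds even for non-symmetrizable channels whose transition probabilities are all $0$ or $1$. Hence there is no computable normal approximation covering all AVCs and all $\eps\in(0,1/2)$, even to first order. The threshold $1/3$ is shown to be sharp for the binary adding AVC, whose $\eps$-capacity is found for $1/3<\eps<1/2$.
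\end{abstract}

\section{Introduction}

The arbitrarily-varying channel (AVC) models a link attacked by a jammer who knows the code but not the message. Csisz\'ar and Narayan found its capacity under cost constraints, both with shared randomness \cite{CNa} and without it \cite{CN}. Finite blocklength theory \cite{PPV} asks for more: the size $M^\star(n,\eps)$ of the best code at a fixed error probability. Kosut and Kliewer \cite{KK} bounded $\log M^\star(n,\eps)$ to second order for all $\eps\in(0,1/2)$. Their bounds are tight for many channels, but they disagree in the leading term whenever shared randomness increases the capacity.

In this paper, we show that this gap cannot be closed in general. The leading coefficient, which is the $\eps$-capacity, is \emph{uncomputable} at certain fixed $\eps<1/2$, although the capacity of the same channels is the value of a convex program. The reason is that a jammer who wants to confuse the decoder must transmit a true codeword. A code can reserve some messages that the jammer cannot afford to imitate, and these survive the attack if the interfering codeword has enough structure. Iterating this idea hides a network coding problem inside a point-to-point channel. The first step of the iteration already occurs in the binary adding AVC, the example left open in \cite{KK}, where it makes the $\eps$-capacity jump at $\eps=1/3$.

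That the $\eps$-capacity can depend on $\eps$ is classical for compound channels \cite{AW}. Known uncomputability results rely on features absent here: channel memory \cite{EPG}, real-valued transition probabilities \cite{BD}, networks \cite{Li,Gauss}, or quantum channels \cite{Quantum}. The idea of encoding group theory in entropy constraints is due to Li \cite{Li} and to K\"uhne and Yashfe \cite{KY,Yashfe}. We need a version with a computable gap and a fixed number of constraints, which we derive in Section~\ref{sec:dep} from the disproof of the Aldous--Lyons conjecture \cite{BCLV,BCV}. The main contribution is the channel construction of Section~\ref{sec:cap}.

\section{Preliminaries}

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$, $d(\cdot,\cdot)$ for Hamming distance, and $h(\cdot)$ for the binary entropy function. Logarithms have base $2$. A function on an alphabet acts on sequences letter by letter. For cost functions $g$ on $\cl X$ and $\ell$ on $\cl S$, let $\cl P(\cl X,\Gamma)$ and $\cl P(\cl S,\Lambda)$ be the sets of distributions with mean cost at most $\Gamma$ and $\Lambda$. Given a distribution $Q$ on $\cl S$, let $QW$ be the channel $\sum_sQ(s)W(y|x,s)$.

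\subsection{Problem Description}

An AVC consists of finite alphabets $\cl X,\cl S,\cl Y$, a channel $W(y|x,s)$ used memorylessly, and the costs above. A state sequence is \emph{affordable} if $\sum_t\ell(s_t)\le n\Lambda$. An $(M,n,\eps)$ code has $M$ codewords, each with $\sum_tg(x_t)\le n\Gamma$, and a deterministic decoder. Its error probability, averaged over messages, must be at most $\eps$ for every affordable state sequence. Let $M^\star(n,\eps)$ be the largest such $M$. The \emph{$\eps$-capacity} is
\[
C_\eps=\liminf_{n\to\infty}\tfrac1n\log M^\star(n,\eps),
\]
and $\overline C_\eps$ denotes the corresponding limit superior.

A conditional distribution $U(s|x)$ is a \emph{symmetrizer} if
\begin{equation}\label{eq:sym}
\sum_sU(s|x')W(y|x,s)=\sum_sU(s|x)W(y|x',s)
\end{equation}
for all $x,x',y$. Let $\ell_U(P)=\sum_{x,s}P(x)U(s|x)\ell(s)$, and let $\Lambda_0(P)$ be its minimum over symmetrizers, or $\infty$ if there are none. We call the AVC \emph{non-symmetrizable} if $\Lambda_0(P)>\Lambda$ for some $P\in\cl P(\cl X,\Gamma)$. In that case the capacity is \cite{CN}
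\begin{equation}\label{eq:cap}
C=\max_{\substack{P\in\cl P(\cl X,\Gamma):\\ \Lambda_0(P)\ge\Lambda}}\ \min_{Q\in\cl P(\cl S,\Lambda)}I(P,QW).
\end{equation}

\section{An Undecidable Packing Problem}\label{sec:dep}

A \emph{dependency system} consists of a finite alphabet $\cl Z$, a positive integer $R$, and seven pairs of functions $(\alpha_j,\beta_j)$ on $\cl Z$, where each $\beta_j$ takes values in $\bbZ_{2^R}$. A set $\cl C\subseteq\cl Z^n$ is a \emph{$\delta$-solution} if
\begin{itemize}
\item $|\cl C|\ge2^{n(R-\delta)}$, and
\item for each $j$, the words of $\cl C$ sharing any one value of $\alpha_j$ take at most $2^{n\delta}$ values of $\beta_j$.
\end{itemize}
Thus in a $0$-solution the sequence $\alpha_j$ determines the sequence $\beta_j$. We write a dependency as $\alpha_j\to\beta_j$.

\begin{theorem}\label{thm:dep}
From a Turing machine $\TM$ one can compute a dependency system and a rational $\delta>0$ with the following properties. If $\TM$ halts, there is a $0$-solution of some length. Otherwise, there is no $\delta$-solution of any length.
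\end{theorem}

The proof relies on three known results. For the first, let $\cl G$ be a finite set, let $\cl K$ be the set of words over $\cl G$ of length at most $\kappa$, including the empty word $\emptyset$, and let $\cl D$ be a family of subsets of $\cl K$. An \emph{action} on $[n]$ assigns a permutation $t\mapsto t\cdot g$ to each $g\in\cl G$. A point $t$ is \emph{good} if $\{w\in\cl K:t\cdot w=t\}\in\cl D$.

\begin{lemma}[\cite{BCLV,BCV}]\label{lem:AL}
From $\TM$ one can compute $\cl G,\kappa,\cl D$ and a rational $\mu>0$ with the following properties. If $\TM$ halts, some action on a finite set has only good points. Otherwise, in every action on $[n]$ at least $\mu n$ points are not good.
\end{lemma}

This is the combination of the main theorems of \cite{BCLV,BCV}, which are phrased in terms of subgroup tests. To obtain the form above, let $\cl D$ be the conjunction of all challenges of the test. Treat each inverse letter $g^{-1}$ as a new generator, and also require $t\cdot gg^{-1}=t$. This changes $\mu$ by a computable factor.

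\begin{lemma}[\cite{Marton}]\label{lem:marton}
A random $S\in\{0,1\}^N$ with $H(S)\ge N-\theta$ can be coupled to a uniform $\Xi$ so that $\bbE\,d(S,\Xi)\le\sqrt{N\theta}$.
\end{lemma}

\begin{lemma}[\cite{FKN}]\label{lem:fkn}
If $f:\{0,1\}^N\to\{\pm1\}$ has Fourier weight at least $1-\theta$ on level one, then $f$ agrees with one of the functions $\pm(-1)^{\xi_c}$ on all but an $O(\theta)$ fraction of inputs $\xi$. The implied constant is absolute.
\end{lemma}

\begin{IEEEproof}[Proof of Thm.~\ref{thm:dep}]
Take $\cl G,\kappa,\cl D,\mu$ from Lemma~\ref{lem:AL}. A \emph{label} is a pair consisting of a bit and a color in $[2|\cl K|+1]$. Let $L=|\cl G|(4|\cl K|+2)^{|\cl K|}$ and $R=3|\cl G|L+1$. A letter of $\cl Z$ consists of
\begin{itemize}
\item labels $y=(y_w)_{w\in\cl K}$ with $\{w:y_w=y_\emptyset\}\in\cl D$;
\item strings $r,r'$ with one bit for each $(g,i)\in\cl G\times\bbZ_L$;
\item strings $a,b$ with two bits for each $(g,i)\in\cl G\times\bbZ_L$.
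\end{itemize}
We may assume $\cl Z$ is nonempty, since otherwise $\TM$ is known not to halt. Let $z$ be the bit of $y_\emptyset$.

In a sequence of length $n$, call $c=(t,g,i)$ a \emph{cell}, and call the cells with a given $(t,g)$ a \emph{block}. There are $N=n|\cl G|L$ cells. Define $\rho(t,g,i)=(t,g,i+1)$ and $(\rho r)_c=r_{\rho c}$. For $T\in\{0,1\}^N$, let $a[T]=(a_{c,T_c})_c$ be the string that selects one of the two bits of each cell, and similarly for $b$.

Fix an encoding of the pairs $(g,(y_w)_{|w|<\kappa})$ by $L$-bit strings of pairwise distinct weights. On block $(t,g)$, let $U$ encode $(g,(y_w(t))_{|w|<\kappa})$, and let $U'$ encode $(g,(y_{gw}(t))_{|w|<\kappa})$. Put
\begin{gather*}
(S^1,T^1)=(r,r'),\qquad(S^2,T^2)=(\rho r,\rho r'),\\
(S^3,T^3)=(r\oplus U,\,r'\oplus U').
\end{gather*}
The seven dependencies are
\begin{gather}
a\to b,\qquad z\to y,\qquad r\to r',\qquad r'\to r,\label{eq:fd1}\\
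(S^e,T^e,b[S^e])\to a[T^e],\qquad e=1,2,3.\label{eq:fd2}
\end{gather}
All of these are letter-by-letter functions. Each right side takes at most $2^R$ values per letter, so we may embed it in $\bbZ_{2^R}$.

\emph{If $\TM$ halts.} Take an action on $[n]$ with only good points. Color $[n]$ so that $t$ and $t\cdot w$ have different colors whenever $w\in\cl K$ and $t\cdot w\ne t$. This is possible because the conflict graph has degree at most $2|\cl K|$. Let $\pi(t,g,i)=(t\cdot g,g,i)$. Choose the $nR$ bits of $(a,z,r)$ freely. Let $y_w(t)$ be the bit $z$ and the color of $t\cdot w$, and set $r'_c=r_{\pi c}$ and $b_{\pi c}=a_c$. Every letter lies in $\cl Z$, and \eqref{eq:fd1} holds. Also $T^e_c=S^e_{\pi c}$ for each $e$, which gives \eqref{eq:fd2}. This is a $0$-solution.

\emph{If $\TM$ does not halt.} Suppose there is a $\delta$-solution, and draw a word uniformly from it. In this proof only, $o(1)$ denotes a quantity bounded by $K\delta^{1/K}$, where $K$ is computable from $\TM$ and does not depend on $n$, and $o(n)=n\cdot o(1)$. We write $S\approx S'$ if $\bbE\,d(S,S')=o(n)$.

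Let $\Omega=(a,b)$ and $V=(y,r,r')$. By \eqref{eq:fd1}, $H(a,z,r)\ge n(R-4\delta)$, and $(a,z,r)$ has exactly $nR$ bits. Using \eqref{eq:fd1} again, we find that $I(\Omega;V)=o(n)$, and that each of
\begin{equation}\label{eq:unif}
H(a),\ H(z|\Omega),\ H(r|\Omega,y),\ H(r'|\Omega)
\end{equation}
is within $o(n)$ of the length of its string. In particular $H(S^e|\Omega)\ge N-o(n)$ for each $e$. Applying Lemma~\ref{lem:marton} given $\Omega$, we may couple $S^e$ to a uniform string $\Xi$, independent of $\Omega$, with $S^e\approx\Xi$. Let $K_e(\cdot|\Omega,\Xi)$ be the conditional law of $V$ in this coupling.

We first show that the map from $S^e$ to $T^e$ does not expand distances. Let $(\Xi,\Xi')$ be any pair with uniform marginals that is independent of $\Omega$. Draw $V\sim K_e(\cdot|\Omega,\Xi)$ and $V'\sim K_{e'}(\cdot|\Omega,\Xi')$ conditionally independently. Let $(S,T)$ be pair $e$ of $V$, and let $(S',T')$ be pair $e'$ of $V'$. We claim that
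\begin{equation}\label{eq:nonexp}
\bbE\,d(T,T')\le\bbE\,d(\Xi,\Xi')+o(n).
\end{equation}
By the independence assumptions,
\[
I(\Omega;V,V')\le I(\Omega;V|\Xi)+I(\Omega;V'|\Xi').
\]
The first term is at most $I(\Omega;V)+H(\Xi\oplus S)=o(n)$, and the second is bounded in the same way. Hence $H(a|V,V')\ge2N-o(n)$. Together, $a[T]$ and $a[T']$ contain $N+d(T,T')$ of the $2N$ bits of $a$. Therefore
\begin{align}
N+\bbE\,d(T,T')-o(n)&\le H(a[T],a[T']\,|\,V,V')\nonumber\\
&\le H(b[S],b[S']\,|\,V,V')+2n\delta\label{eq:usefd}\\
&\le N+\bbE\,d(S,S')+2n\delta,\nonumber
\end{align}
where \eqref{eq:usefd} follows from \eqref{eq:fd2}. Since $S\approx\Xi$ and $S'\approx\Xi'$, this proves \eqref{eq:nonexp}.

Now take $e=e'=1$, and obtain $\Xi'$ from $\Xi$ by flipping each bit with probability $1/4$. Let $f_c(\xi)=\bbE[(-1)^{T_c}|\Omega,\Xi=\xi]$. By \eqref{eq:nonexp}, the average of $\sum_J2^{-|J|}\hat f_c(J)^2$ over $c$ and $\Omega$ is at least $1/2-o(1)$. By \eqref{eq:unif} and Pinsker's inequality, the average of $\hat f_c(\emptyset)^2$ is $o(1)$. Since $\|f_c\|_2\le1$, the level-one weight of $f_c$ is $1-o(1)$ on average. Moreover $\|f_c-\operatorname{sgn}f_c\|_2^2\le1-\|f_c\|_2^2$. Applying Lemma~\ref{lem:fkn} to $\operatorname{sgn}f_c$, we obtain a map $\pi$ on cells and bits $\sigma_c$, depending only on $\Omega$, such that
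\[
T^1\approx\Phi(\Xi),\qquad\text{where }\Phi(\xi)_c=\xi_{\pi c}\oplus\sigma_c.
\]
As $H(T^1|\Omega)\ge N-o(n)$, the image of $\pi$ has $N-o(n)$ cells on average. We may therefore modify $\pi$ to be a bijection, so that $\Phi$ preserves distances. Applying \eqref{eq:nonexp} with $e'=1$ and $\Xi'=\Xi$ gives
\begin{equation}\label{eq:same}
T^e\approx\Phi(S^e),\qquad e=1,2,3.
\end{equation}

Cases $1$ and $2$ of \eqref{eq:same} give $\rho\Phi(\Xi)\approx\Phi(\rho\Xi)$. These two strings differ with probability $1/2$ at each cell where $\pi\rho c\ne\rho\pi c$. Hence, on average, $\pi$ maps all but $o(n)$ blocks onto blocks. Cases $1$ and $3$ give $U'\approx(U_{\pi c})_c$. The encoding has distinct weights, so for all but $o(n)$ blocks $(t,g)$ on average, the image is a block $(t',g)$ with the same $g$, and
\[
y_{gw}(t)=y_w(t')\qquad\text{for all }|w|<\kappa.
\]
For each $g$, the partial map $t\mapsto t'$, defined whenever $\pi$ maps block $(t,g)$ onto block $(t',g)$, is injective. Extend it to a permutation $t\mapsto t\cdot g$. This action depends only on $\Omega$. By induction on $|w|$, for all but $o(n)$ points $t$ on average,
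\begin{equation}\label{eq:transport}
y_w(t)=y_\emptyset(t\cdot w)\qquad\text{for all }w\in\cl K.
\end{equation}

Finally, use \eqref{eq:unif} to couple $z$ to a uniform $\tilde z\approx z$ that is independent of $\Omega$. At least $\mu n$ points $t$ are not good. For each of them, with probability at least $2^{-|\cl K|}$ given $\Omega$, we have $\tilde z(t\cdot w)\ne\tilde z(t)$ for every $w\in\cl K$ that moves $t$. If in addition \eqref{eq:transport} holds at $t$, and $z=\tilde z$ on $t\cdot\cl K$, then
\[
\{w:y_w(t)=y_\emptyset(t)\}=\{w:t\cdot w=t\}\notin\cl D,
\]
contrary to the definition of $\cl Z$. Thus $\mu2^{-|\cl K|}\le o(1)$, which is false for a computable $\delta>0$.
\end{IEEEproof}

\section{$\eps$-Capacity Bounds}\label{sec:cap}

The following theorem is our main result. Let
\[
\cl E=[0.49903,\,0.49905]\ \cup\ \big(\tfrac12-2^{-150},\,\tfrac12\big).
\]

\begin{theorem}\label{thm:main}
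Fix $\eps\in\cl E$ and an integer $A\ge2$. From a Turing machine $\TM$ one can compute an integer $R$ and a non-symmetrizable AVC, with transition probabilities in $\{0,1\}$, rational state costs and no input constraint, such that
\begin{align*}
C_\eps&\ge R-1&&\text{if $\TM$ halts},\\
\overline C_\eps&\le R-A&&\text{otherwise}.
\end{align*}
\end{theorem}

Since the halting problem is undecidable and $M^\star(n,\eps)$ can be found by exhaustive search, we obtain the following.

\begin{corollary}
Fix a rational $\eps\in\cl E$. No algorithm approximates $C_\eps$ or $\overline C_\eps$ to within a fixed additive constant for all non-symmetrizable AVCs. No algorithm finds, for each such AVC, a blocklength at which $\frac1n\log M^\star(n,\eps)$ is within one bit of $C_\eps$.
\end{corollary}

In particular, $C_\eps$ has no formula that optimizes information quantities over auxiliary variables with computably bounded alphabets. The situation is different for smaller $\eps$. The next theorem combines the two attacks of \cite{CN}; we include it for comparison and do not claim it as new.

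\begin{theorem}\label{thm:third}
For a non-symmetrizable AVC and $\eps\in(0,1/3)$, $C_\eps=\overline C_\eps=C$.
\end{theorem}

The constant $1/3$ is sharp. Consider the \emph{binary adding AVC}, in which $\cl X=\cl S=\{0,1\}$, $y=x+s$ over the integers, $g(x)=x$ and $\ell(s)=s$. The bounds of \cite{KK} do not match when $1/2<\Lambda<\Gamma$.

\begin{theorem}\label{thm:adder}
For the binary adding AVC with $1/2<\Lambda<\Gamma\le1$ and any $\eps\in(1/3,1/2)$,
\[
C_\eps=\overline C_\eps=\min\{1/2,\,h(\Lambda)\}.
\]
This exceeds the capacity, which is at most $h(\Lambda)/2$.
\end{theorem}

\begin{remark}
Thm.~\ref{thm:main} rules out a method that works for all channels. It does not conflict with exact results for particular classes, such as those of \cite{KK}. We do not know whether $C_\eps$ is uncomputable for every $\eps\in(1/3,1/2)$.
\end{remark}

Before proving these theorems, we construct the channel for Thm.~\ref{thm:main} and state three lemmas about it. Fix an integer $k\ge8$ with
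\[
\eps>\eps_k=\frac{2^k-1}{2^{k+1}-1}.
\]
Take a dependency system, and read the subscripts of $\alpha_i,\beta_i$ modulo $7$. Choose an integer $B\ge2$ with $|\cl Z|\le2^B$ and $R\le B$. Set
\begin{gather*}
\gamma=\frac1{1000B},\qquad q=\frac1\gamma\left\lceil\frac1{\eps-\eps_k}\right\rceil+1,\\
\lambda_i=(\gamma/B)^{i-1},\qquad\Delta=\lceil\log((k+1)q)\rceil+3.
\end{gather*}
Note that $q$ is odd, and that $\Delta=O(\log B)$ for fixed $k$ and $\eps$.

\emph{Inputs.} An input letter is a triple $(j,\tau,v)$. It has a \emph{mode} $j\in\{0,\ldots,k\}$, a \emph{tag} $\tau\in\bbZ_q$, and a \emph{body} $v$. The body lies in $\cl Z$ if $j=1$, and in $\bbZ_{2^R}$ otherwise. We call $(j,\tau)$ the \emph{header}.

\emph{States.} There is one state of \emph{level} $0$, with cost $0$. Every other state is a pair $(i,x')$ of a level $i\in[k]$ and a \emph{forged} input letter $x'$. Its cost is
\[
\ell(i,x')=\begin{cases}-\lambda_i&\text{if $x'$ has mode less than $i$},\\ \lambda_i/B&\text{otherwise}.\end{cases}
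\]
The budget is $\Lambda=0$. Adding $1$ to all costs and to $\Lambda$ gives an equivalent channel with nonnegative costs.

\emph{Outputs.} The output always shows the level. At level $0$ it also shows the header of the input, and its body if the mode is $0$. At level $i\ge1$ it shows an \emph{unordered} pair of records, one for the input letter and one for the forged letter. The record of $(j,\tau,v)$, when the other letter is $(j',\tau',v')$, consists of $(j,\tau)$ together with the first of the following that applies:
\begin{equation}\label{eq:record}
\begin{cases}
v&\text{if }j=0,\\
v+\beta_i(v')&\text{if }i\ge2\text{ and }(j,j')=(i,1),\\
\alpha_i(v)&\text{if }i\ge2\text{ and }(j,j')=(1,i),\\
v&\text{if }j\le i\text{ and }j'<i,\\
\text{nothing}&\text{otherwise}.
\end{cases}
\end{equation}
In the second case we say that the body is \emph{masked}. The output is unchanged if the input letter and the forged letter are exchanged.

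Informally, at level $i$ the jammer can afford to imitate codewords of mode below $i$, and it erases the bodies of modes above $i$. Mode $i$ survives, provided that the decoder can remove the mask produced by a codeword of mode $1$.

\begin{lemma}\label{lem:basic}
This AVC is non-symmetrizable. Moreover, suppose an affordable state sequence never uses level $0$, and all its forged letters have mode $j$. Then at most $\gamma n$ of its letters have level at most $j$.
\end{lemma}
\begin{IEEEproof}
Let $U$ satisfy \eqref{eq:sym}. Since the output shows the level, the distribution $(w_i)$ of the level under $U(\cdot|x')$ does not depend on $x'$. Take $x$ with a different header from $x'$. Every output on the right of \eqref{eq:sym} contains the header of $x'$. Hence $w_0=0$, and $U(\cdot|x')$ always forges the header of $x'$. If $P$ gives the modes below $i$ total probability $P_{<i}$, then
\[
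\ell_U(P)=\sum_{i=1}^kw_i\lambda_i\left(\frac{1-P_{<i}}B-P_{<i}\right).
\]
This is positive whenever $P_{<k}<1/(B+1)$.

The second claim is trivial for $j=0$. For $j\ge1$, each letter of level at most $j$ costs at least $\lambda_j/B$, and every other letter costs at least $-\lambda_{j+1}=-\gamma\lambda_j/B$.
\end{IEEEproof}

\begin{lemma}\label{lem:ach}
If the system has a $0$-solution, then $C_\eps\ge R-1$.
\end{lemma}
\begin{IEEEproof}
Concatenating and padding a $0$-solution gives, for every large $n$, a set of $2^{nR-O(1)}$ words on which each $\alpha_i$ determines $\beta_i$. Call a set \emph{separated} if its distinct words are at distance more than $4\gamma n$. By greedy coloring, the words over an alphabet of size at most $2^B$ can be split into at most $2^{n(h(4\gamma)+4\gamma B)}\le2^{n/16}$ separated sets. Apply this to the solution and to its seven images under the $\alpha_i$. We obtain a separated subset $\cl C_1$, of size $2^{n(R-1/2)-O(1)}$, whose images $\alpha_i(\cl C_1)$ are all separated. For $j\ne1$, take separated sets $\cl C_j\subseteq\bbZ_{2^R}^n$. Discard words so that $|\cl C_j|=2^{k-j}2^{n(R-1)}$ for every $j$.

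The codewords are all sequences with a constant header $(j,\tau)$ and with bodies forming a word of $\cl C_j$. Mode $j$ holds a fraction $m_j=2^{k-j}/(2^{k+1}-1)$ of the messages, and
\begin{equation}\label{eq:balance}
\tfrac12(m_0+\cdots+m_{i-1})+m_i=m_0=1-\eps_k
\end{equation}
for every $i$. Say that a tag $\tau$ \emph{beats} $\tau'$ if $\tau-\tau'\in\{1,\ldots,(q-1)/2\}$.

The decoder first selects a header. A header is \emph{plausible} if it occurs in every output letter, and the state sequence would be affordable if this header were the transmitted one. This can be checked, since cost depends only on levels and modes. The transmitted header is plausible. A second header is plausible only if level $0$ never occurs and that header is forged at every letter. If there are two plausible headers, with modes $j$ and $j'$, then by Lemma~\ref{lem:basic} all but $\gamma n$ letters have level above $\max\{j,j'\}$. At these letters both bodies are shown. The decoder discards a header unless its bodies at these letters agree with a word of the corresponding code. The transmitted header is never discarded. If both remain, the decoder selects the one whose tag beats the other, breaking ties arbitrarily.

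Having selected $(j,\tau)$, the decoder reads the bodies, masked or not, at the letters where exactly one record has this header. Missing entries are filled arbitrarily. If $j\ge2$, it also reads the values of $\alpha_j$ on the other record, wherever that record has mode $1$ and the level is at least $j$. It finds the nearest word in $\alpha_j(\cl C_1)$, and subtracts the corresponding values of $\beta_j$ from the masked bodies. It then outputs the nearest word of $\cl C_j$.

Fix an affordable state sequence. Call it a \emph{forgery} if it avoids level $0$, forges a constant header $(j',\tau')$, and has bodies within distance $\gamma n$ of some $c'\in\cl C_{j'}$.

If it is not a forgery, the transmitted header is always selected. Fewer than $1/\gamma$ tags are forged more than $\gamma n$ times. A message of mode $0$ with any other tag is read with at most $\gamma n$ errors, and so it is decoded correctly. The probability of success is at least $m_0-1/(\gamma q)\ge1-\eps$.

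If it is a forgery, let $i$ be the largest integer such that at most $\gamma n$ letters have level below $i$. By Lemma~\ref{lem:basic}, $j'<i\le k$. Two kinds of messages are decoded correctly.
\begin{itemize}
\item Suppose the message has mode $j<i$ and its tag beats $\tau'$. Its header is selected, and its body is shown at every letter of level at least $i$.
\item Suppose the message has mode $i$. The forged header is not plausible, by Lemma~\ref{lem:basic} and the maximality of $i$. If $j'\ne1$, the body is shown at every letter of level at least $i$. If $j'=1$, the decoder reads $\alpha_i(c')$ with at most $2\gamma n$ errors. It therefore recovers $\alpha_i(c')$ and hence $\beta_i(c')$. After subtraction it holds the transmitted bodies with at most $2\gamma n$ errors.
\end{itemize}
By \eqref{eq:balance}, the probability of success is at least $m_0-1/(2q)\ge1-\eps$.
\end{IEEEproof}

\begin{lemma}\label{lem:conv}
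Suppose that $\eps<1/2$, that the system has no $(A+\Delta)$-solution, and that $\overline C_\eps>R-A$. Then
\begin{equation}\label{eq:conv}
1-2\eps\le2^{-k}\max_{0\le u\le1-\eps}u\,(1-u/14)^{\lfloor(k-1)/7\rfloor}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
A single word is an $R$-solution, so $R>A+\Delta$. Take $(M,n,\eps)$ codes with $M\ge2^{n(R-A)}$ and $n\to\infty$. We pass to subsequences so that all fractions below converge, and we work with their limits.

Let $\cl F_i$ be the set of messages whose codeword has at least $n/B$ letters of mode less than $i$. These sets increase from $\cl F_0=\emptyset$ to $\cl F_{k+1}$, which contains all messages. Let $\cl L_i=\cl F_{i+1}\setminus\cl F_i$. Let $F_i$ and $\nu_i$ be the fractions of messages in $\cl F_i$ and $\cl L_i$.

\emph{Attack $0$} uses level $0$ throughout. For $i\in[k]$, \emph{attack $i$} uses level $i$ throughout, and forges the codeword of a uniformly chosen $x'\in\cl F_i$. This is affordable by the definition of $\cl F_i$.

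Under attack $i$, the output does not depend on transmitted bodies of mode above $i$. For a fixed state sequence, the messages outside $\cl F_{i+1}$ thus produce at most $((k+1)q)^n2^n\le2^{n(\Delta-2)}$ outputs. A vanishing fraction of all messages is therefore decoded from outside $\cl F_{i+1}$. For distinct $x,x'\in\cl F_i$, sending $x$ against $x'$ gives the same output as sending $x'$ against $x$. Hence at most $(|\cl F_i|+1)/2$ messages of $\cl F_i$ are decoded on average. Let $\sigma_i$ be the probability under attack $i$ that the message is in $\cl L_i$ and is decoded correctly. We have shown that
\[
1-\eps\le F_i/2+\sigma_i,\qquad i=0,\ldots,k.
\]
(The case $i=0$ ensures that $\cl F_i$ is nonempty for $i\ge1$.) With $u_i=2(1-\eps)-F_i$, this reads
\begin{equation}\label{eq:rec}
u_i/2\le\sigma_i\le\nu_i=u_i-u_{i+1}.
\end{equation}
Thus $u_{i+1}\le u_i/2$ and $u_1\le1-\eps$, while $u_{k+1}=1-2\eps>0$. It remains to improve \eqref{eq:rec} at some levels.

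For a message $x$, let $\omega(x)$ list the headers of its codeword and the bodies of mode $0$. Let $z(x)\in\cl Z^n$ list the bodies of mode $1$, with a fixed letter $z_0$ in all other positions. For some fixed state sequence of attack $1$, a set $\cl H\subseteq\cl L_1$ holding a fraction at least $u_1/2$ of all messages is decoded correctly. At level $1$ the output depends on the message only through $(\omega,z)$. So this pair is injective on $\cl H$. Also, $\omega$ takes at most $2^{n(\Delta-2)}$ values on $\cl L_1$.

For each dependency $j$, divide $\cl H$ into \emph{classes} according to $(\omega(x),\alpha_j(z(x)))$. Call $x\in\cl H$ \emph{$j$-light} if at most a fraction $2^{-n(A+\Delta)}$ of its class shares its value of $\beta_j(z(x))$. Suppose that at least $2^{-n}M$ messages of $\cl H$ are light for no $j$. Keep those with the most common $\omega$. Their words $z(x)$ are distinct, and there are at least $2^{n(R-A-\Delta)}$ of them. For each $j$, those with a given $\alpha_j$ take at most $2^{n(A+\Delta)}$ values of $\beta_j$. This is an $(A+\Delta)$-solution, contrary to assumption. Hence, for some $j$, the $j$-light messages form a fraction at least $u_1/14$ of all messages.

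Now let $2\le i\le k$ with $i\equiv j\pmod7$, so that $\cl H\subseteq\cl F_i$. Fix a class $\cl J$. We count the pairs of a transmitted $x\in\cl L_i$ and a forged $j$-light $x'\in\cl J$ that are decoded correctly at level $i$. Define the \emph{transcript} of a pair to consist of
\begin{itemize}
\item the headers of $x$;
\item both bodies, wherever $x$ has mode less than $i$;
\item $v_t+\beta_j(z_t(x'))$ at every other position $t$, where $v_t$ is the body of $x$.
\end{itemize}
By \eqref{eq:record}, the transcript and the class determine the output. Since $x\notin\cl F_i$, there are at most
\[
((k+1)q)^n\,2^{2n}\,2^{nR}\le2^{n(R+\Delta-1)}
\]
transcripts. Each is decoded to a single message $x$, and together with $x$ it determines $\beta_j(z(x'))$. Each transcript thus accounts for at most $|\cl J|2^{-n(A+\Delta)}$ correctly decoded pairs. Summing over transcripts and classes gives at most $|\cl H|M2^{-n}$ such pairs.

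So messages of $\cl L_i$ are almost never decoded when $x'$ is $j$-light, an event of probability at least $u_1/14$. With $\theta=1-u_1/14$, we get $\sigma_i\le\theta\nu_i$. Then \eqref{eq:rec} gives
\[
u_{i+1}\le\left(1-\frac1{2\theta}\right)u_i\le\frac\theta2\,u_i.
\]
There are at least $\lfloor(k-1)/7\rfloor$ such levels $i$, and \eqref{eq:conv} follows.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Thm.~\ref{thm:main}]
We first choose $k$ so that $\eps>\eps_k$ and \eqref{eq:conv} fails. If $\eps\in[0.49903,0.49905]$, take $k=8$. Then $\eps_k=255/511<0.49903$. The left side of \eqref{eq:conv} is at least $0.0019$, and the right side is less than $0.00189$. Otherwise $\eps\in(\eps_k,\eps_{k+1}]$ for some $k\ge148$. The left side is then at least $1/(2^{k+2}-1)$. The right side is at most
\[
2^{-k}\max_{u\ge0}\,ue^{-21u/14}=2^{-k}\,\frac2{3e}<2^{-k-2}.
\]

Take the system and the number $\delta$ from Thm.~\ref{thm:dep}. Group $m$ letters into one, replacing $\cl Z$ by $\cl Z^m$ and $R$ by $mR$, and embedding the values of each $\beta_j$ in $\bbZ_{2^{mR}}$. If $\TM$ halts, the new system has a $0$-solution, obtained by concatenation. Otherwise it has no $m\delta$-solution. For the new system $B=O(m)$, so $\Delta=O(\log m)$. We can therefore compute an $m$ with $m\delta\ge A+\Delta$. Lemmas~\ref{lem:basic}--\ref{lem:conv}, applied to the AVC of the new system, complete the proof.
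\end{IEEEproof}

\begin{IEEEproof}[Proof of Thm.~\ref{thm:third}]
Only the converse is needed. The function $\Lambda_0$ is concave, and the constraint on it in \eqref{eq:cap} is strictly feasible. By Lagrange duality and the minimax theorem, there are $\lambda\ge0$, $Q\in\cl P(\cl S,\Lambda)$ and a symmetrizer $U$ such that
\begin{equation}\label{eq:lag}
I(P,QW)+\lambda(\ell_U(P)-\Lambda)\le C
\end{equation}
for all $P\in\cl P(\cl X,\Gamma)$. If there is no symmetrizer, this holds with the second term omitted. Consider a code of rate at least $C+3\delta$. Let $\cl F$ be the set of messages whose codeword type has $I(P,QW)>C+\delta$, and let $F$ be their fraction.

First draw the states i.i.d.\ from $Q$, mixed with a small weight on a cheapest state. The sequence is then affordable with probability $1-o(1)$, and by convexity each mutual information rises by at most $\delta$. The strong converse for memoryless channels, applied to each type, shows that the error probability is at least $1-F-o(1)$.

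Next, if $\cl F$ is nonempty, pass a uniformly chosen codeword of $\cl F$ through $U$. By \eqref{eq:lag}, $\lambda>0$ and $\ell_U(P)\le\Lambda-\delta/\lambda$ on $\cl F$, so the result is affordable with probability $1-o(1)$. By \eqref{eq:sym}, the error probability is at least $F/2-o(1)$. Finally, $\max\{1-F,F/2\}\ge1/3$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Thm.~\ref{thm:adder}]
Uniform i.i.d.\ states are affordable with probability $1-o(1)$, and they create an erasure channel of capacity $1/2$. Hence $\overline C_\eps\le1/2$. Since $\Lambda_0(P)=P(1)$, the same states show that $C\le h(\Lambda)/2$. At most $2^{nh(\Lambda)}$ words have weight above $\Lambda n$. At any larger rate, a vanishing fraction of messages is decoded from such words, and the jammer can send a uniformly chosen codeword of the other kind. The error probability is then at least $1/2-o(1)$. This proves the converse.

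For achievability, let $R<\min\{1/2,h(\Lambda)\}$. Choose $p\in(\Lambda,\Gamma)$ and $\gamma>0$ such that $p-3\gamma>\Lambda$, $2R+h(2\gamma)<1$ and $R+h(2\gamma)<h(p)$. Let $M_0=\lceil2^{nR}\rceil$. Draw a set $\cl A$ of $2M_0$ independent uniform words, and a set $\cl B$ of $M_0$ independent uniform words of weight $\lceil pn\rceil$. We claim that, after deleting $o(M_0)$ words of $\cl A$, the following can be arranged.
\begin{enumerate}
\item The words of $\cl A$ have weight within $\gamma n$ of $n/2$, and pairwise distances above $2\gamma n$.
\item For each $x'\in\cl A$ and all but $o(M_0)$ words $x\in\cl B$, no $(\tilde x,\tilde x')\in\cl B\times\cl A$ with $\tilde x\ne x$ has $d(x+x',\tilde x+\tilde x')\le2\gamma n$.
\item For each $s$ and all but $o(M_0)$ words $x\in\cl A$, no other $\tilde x\in\cl A$ with $d(\tilde x,s)>\gamma n$ agrees with $s$ wherever $x$ does.
\end{enumerate}
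Property 1 follows from a union bound and expurgation. So does property 2. There the terms with $\tilde x'=x'$ contribute at most $2^{n(R+h(2\gamma)-h(p)+o(1))}$, and the others at most $2^{n(2R+h(2\gamma)-1+o(1))}$.

For property 3 we expose the words one at a time, as in \cite{CN,KK}. Identify $x\oplus s$ with its support. With probability $1-o(1)$, for all $s$ and $i$, the number of supports of size $i$ is at most $n^2\max\{1,2M_0\binom ni2^{-n}\}$. The probability that a uniform set has size at most $(1/2+\gamma)n$ and contains a given $i$-set is at most $\min\{2^{-i},2^{(1/2+\gamma)n}/\binom ni\}$. So, as long as the earlier words obey the counting bound, the next support has size above $(1/2+\gamma)n$, or contains an earlier support of size above $\gamma n$, with conditional probability at most
\[
e^{-2\gamma^2n}+n^3\big(2^{-\gamma n}+2M_02^{(\gamma-1/2)n}\big).
\]
This is exponentially small, because $R<1/2-\gamma$. The probability that it happens $M_0/n$ times is therefore doubly exponentially small. A union bound over $s$, for both orders of exposure, gives property 3.

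The code is $\cl A\cup\cl B$. Fix a tournament on $\cl A$ in which each word beats half of the others, up to rounding. The decoder lists all $\tilde x\in\cl A$ for which $y-\tilde x$ is an affordable state sequence. If the list has one word, it outputs that word. If it has two, it outputs the winner. If it is empty, it outputs $\tilde x$ from a pair $(\tilde x,\tilde x')\in\cl B\times\cl A$ minimizing $d(y,\tilde x+\tilde x')$.

If $s$ is not within distance $\gamma n$ of $\cl A$, then by property 3 almost all of $\cl A$ is decoded correctly. Otherwise $s$ is within $\gamma n$ of a unique $x'\in\cl A$. For almost all $x\in\cl A$ the list is contained in $\{x,x'\}$, so at least half of $\cl A$, up to $o(M_0)$ words, is decoded correctly. For $x\in\cl B$, the entries of $y-\tilde x$ sum to at least $(p-3\gamma)n>\Lambda n$ for every $\tilde x\in\cl A$. The list is then empty, and by property 2 almost all of $\cl B$ is decoded correctly. In both cases the error probability is at most $1/3+o(1)$.
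\end{IEEEproof}

\end{document}
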